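# Poincaré Recurrences with Exponent One at Almost Every Parameter of a Generically Perturbed Standard Map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We perturb the kick of the standard map at large $K$ by a generic function that is $C^r$ in the phase and $C^1$ in $K$. We prove that for almost every $K$ the lower decay exponent of Poincaré recurrences is $1$, the smallest value that conservation of area allows. Thus neither $p=3$ nor any other $p>1$ is universal for such families, even after a null set of parameters is discarded. The mechanism is a homoclinic tangency that passes through two folds and barely responds to changes of $K$.

---

In an area-preserving map with divided phase space, the probability $P(\tau)$ that a return to a given region takes longer than $\tau$ decays slowly. Early computations gave $P\propto\tau^{-p}$ with $p\approx1.5$ [1,2]. Scaling at a critical golden curve suggests a value close to 3 [3], and Chirikov and Shepelyansky [4] argued that $p=3$ is the asymptotic exponent for that curve and for a general chaos border. Weiss, Hufnagel and Ketzmerick [5] found numerically that other structures dominate the long recurrences. Markov tree models [6] with random rates then led to the present conjecture of a universal $p\approx1.57$ [7,8]; see also [9]. These values come from simulations or statistical models.

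It is known rigorously that the standard map has dense homoclinic tangencies at large $K$, and infinitely many islands for a residual set of such $K$ [10,11]. Perturbing a tangency produces arbitrarily degenerate periodic orbits [12], and degenerate orbits can be very sticky [13]. But residual sets may have zero measure, as happens for the simplest islands [14]. Such results therefore leave room for a universal exponent at almost every parameter.

A stronger test is Kolmogorov's: a property is typical if it holds at almost every parameter of a generic family. Berger showed how to reach such statements by making tangencies persist along parameter intervals [15]. His constructions and their recent extensions [16,17] use non-invertible maps or at least three dimensions. For surface diffeomorphisms, related phenomena are known for a dense set of families [18]. In the area-preserving case KAM curves have been used instead [19], but they also shield the resulting orbits from the chaotic sea. Here we obtain persistent tangencies in the sea itself, and use them to determine the lower recurrence exponent.

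Consider the map of the torus
$$
\bar y=y-\frac K{2\pi}\sin2\pi x+w(x,K),\qquad \bar x=x+\bar y \pmod 1 .\tag{1}
$$
Fix $r\ge6$. Let $\mathcal W$ be the open ball of radius $1/10$ in $C^1([K_1,K_2],C^r(\mathbb T))$, with norm $\max|\partial_K^i\partial_x^jw|$ over $i\le1$, $j\le r$. Let $U$ be a non-empty open set of diameter at most $10^{-7}$. Let $P(\tau)$ be the fraction of its area whose first return time exceeds $\tau$.

> **Theorem.** There is $K_0(r,U)$ with the following property. If $K_0\le K_1<K_2$, then for every $w$ in a residual subset of $\mathcal W$ and Lebesgue almost every $K\in[K_1,K_2]$,
> $$\liminf_{\tau\to\infty}\frac{\ln(1/P(\tau))}{\ln\tau}=1 .\tag{2}$$
> For the same $w$ and $K$ the map has infinitely many KAM islands.

Let $\mu(\tau)$ be the area of the points whose first entry time into $U$ is finite and at least $\tau$. Kac's identity [20] gives
$$
\mu(\tau)=|U|\sum_{t\ge\tau}P(t).\tag{3}
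$$
Hence $P=O(1/\tau)$, and a bound $P=O(\tau^{-p})$ with $p>1$ would give $\mu=O(\tau^{1-p})$. Let $\bar\mu(\tau)\le\mu(\tau)$ be the area of the points that avoid the closure $\bar U$ before time $\tau$ and enter $U$ later. We shall prove:

> **(A)** Let $w\in\mathcal W$ be $C^\infty$, let $I$ be a parameter interval with $|I|\le10^{-3}$, and let $l\ge1$. After an arbitrarily small perturbation supported over $I$, a subset of $I$ of measure at least $|I|/5$ satisfies
> $$\bar\mu(\tau)>\tau^{-1/l}\quad\text{for some }\tau\ge l.\tag{4}$$
> The same is true with (4) replaced by the existence of an elliptic orbit of period above $l$, with nonzero twist and no resonance of order $\le4$.

This implies the theorem. Both properties are open in $(w,K)$, the first by Fatou's lemma. So, for each $l$ and each short rational interval $I$, the families for which a property holds on more than a tenth of $I$ form an open dense set. In the intersection of all these sets, Lebesgue's density theorem gives both properties for all $l$ at almost every $K$. Then (3) yields (2), and the twist theorem [21] yields the islands.

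To prove (A) we first code the hyperbolic orbits, as in the anti-integrable limit [22]. With $y_j=x_j-x_{j-1}$, the map becomes
$$
x_{j+1}+x_{j-1}=G(x_j)\pmod1,\qquad G=2x-\frac K{2\pi}\sin2\pi x+w.\tag{5}
$$
The zeros of $G'$, called folds, lie near $\pm1/4$. Let $x_c$ be the fold farther from the $x$-projection of $U$. Cut the circle at the other point $\pm1/4$ and lift all $x_j$ to the resulting unit interval.

We forbid four arcs of length $b=10^{-6}$. Two are centred at $\pm1/4$, and one contains the projection of $\bar U$ in its middle half. The fourth, $B$, is reserved for perturbations. Choose it at distance at least $1/100$ from the other three, and so that $G(x_c)-B$ stays at that distance from all four for $K\in I$. These conditions exclude only part of the circle. Let $\mathcal G$ be the complement of the four arcs.

A *letter* is an inverse branch $x_j=g(x_{j-1}+x_{j+1})$ of (5), specified by a monotone piece of $G$ and an integer. We use letters whose images meet $\mathcal G$, called ordinary, or meet $B$. Their images have length $O(1/K)$, and there are at least $K/2$ ordinary letters. Constants in estimates by powers of $K$ are absolute. The constants $c,C$, and those implied by $\asymp$, may depend on $w$ and $I$. We need three facts.

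(i) A finite word with two boundary values, or an infinite word with one, determines a unique solution of (5), because the inverse branches define a contraction of ratio $O(1/K)$. Differentiating the fixed point equation bounds the derivatives of each fixed order, in boundary values and parameters, uniformly in the word. The influence of a distant letter or boundary value decays geometrically.

(ii) Put $D_j=|\partial x_j/\partial x_1|$ at fixed $x_0$. Linearizing (5) gives $D_{j+1}/D_j=|G'(x_j)|+O(1/K)$, which lies between a constant times $K$ and $2K$. By (i) these products have bounded distortion. They are tridiagonal determinants, so they are invariant under reversal of the word and multiplicative under concatenation up to a bounded factor. For boundary values $u=x_0$ and $v=x_k$,
$$\partial x_1/\partial v=\partial x_{k-1}/\partial u=\pm1/D_k.$$

(iii) For an infinite word $\alpha$, let $F_\alpha(u)$ be the value of $x_1$ when $x_0=u$. Call $t_\alpha=F_\alpha(x_c)$ its *label*. If $\alpha,\alpha'$ first differ at place $j$, their values of $x_j$ differ by at least a constant times $1/K$. Indeed, either the monotone pieces differ, or the integers differ while the values of $x_{j+1}$ differ by less than $1-b/2$, because of the cut. Applying (ii) to divided differences gives
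$$
|t_\alpha-t_{\alpha'}|\asymp1/D_j,\qquad \partial_u\ln|F_\alpha-F_{\alpha'}|=O(1).\tag{6}
$$

Repeating an ordinary letter with $G'>0$ gives a saddle fixed point $O$ with positive multipliers. Its unstable manifold meets $U$ when $K$ is large. To see this, take a point $(x_{-1},x_0)$ of $U$ with $x_{-1}\ne\pm1/4$. Follow the repeated letter of $O$ by one branch whose image is near $x_{-1}$, and use $x_0$ as the boundary value.

Put $N=r+1$. In the middle half of $B$ fix $2N$ disjoint arcs $J_i,J_i'$ of equal length, with disjoint neighbourhoods. Let $\chi_i$ be a bump supported in the neighbourhood of $J_i$ and equal to 1 near $J_i$.

A past word $\alpha$, read backwards in time, and a future word $\gamma$ join at $x_0=u$ when $G(u)-F_\alpha(u)-F_\gamma(u)$ is an integer. This function has a unique extremum near the fold, at $u=x_c+O(K^{-2})$. If the extremal value is an integer, we call the resulting orbit a *fold orbit*. We require all letters to be ordinary except the first letter of $\gamma$.

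> **(B)** Let $J$ be one of the $2N$ arcs and $\ell=100^{-n}|J|$, with $n$ large. For every $K\in I$ there are at least $\ell^{-1/2}$ fold orbits with $x_1$ within $O(K^{-3})$ of $J$, whose values of $x_1$ are at least $10\ell$ apart.

This is a counting form of Newhouse's thickness argument, and we prove it by Schmidt's method of nested intervals [23]. By (6) the extremal value is $G(x_c)-t_\alpha-t_\gamma+R$, where $R=O(K^{-3})$ has Lipschitz constant $O(K^{-2})$ in the labels. Extend $R$ to the plane with these bounds. The condition for a fold orbit then reads $t_\alpha=\varphi(t_\gamma)$, where $\varphi$ has difference quotients $-1+O(K^{-2})$ and $\varphi(J)\subset\mathcal G$. We need points $t\in J$ for which both orbits starting at $x_0=x_c$, with $x_1=t$ and with $x_1=\varphi(t)$, stay in $\mathcal G$ for all $j\ge2$.

Call an interval $T\subset J$ *safe* if, for both orbits, every $t\in T$ and every $j\ge2$,
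$$
x_2,\dots,x_{j-1}\in\mathcal G\ \text{ and }\ D_j|T|\le10^{-3}\quad\Longrightarrow\quad x_j\in\mathcal G .
$$
The arc $J$ is safe for large $K$. Divide a safe $T$ into 100 equal parts. A part can fail only at a point $t$ where some $x_j$ first leaves $\mathcal G$ and $10^{-3}<D_j|T|\le10^{-1}$.

In that case $D_{j-1}|T|=O(1/K)$, so $D_j$ varies on $T$ by less than a factor 2. For each of the two orbits only one $j$ can occur, and $x_j$ sweeps monotonically an arc shorter than $1/2$. Each forbidden arc therefore pulls back to an interval shorter than $|T|/100$, which meets at most two parts. Four arcs and two orbits spoil at most 16 parts.

Thus $84^n$ intervals of length $\ell$ contain a suitable $t$. Keep every 22nd one. By (6), passing from the label to the actual $x_1$ changes distances by less than a factor 2. This proves (B).

A tangency at a single fold unfolds with speed close to $|\partial_KG(x_c)|$, which exceeds $1/20$. No small perturbation can make it persist. The main new step is to join two folds so that their speeds cancel.

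> **(C)** After an arbitrarily small perturbation there are finitely many disjoint intervals in $I$, of total length at least $0.45|I|$, on each of which $O$ has $N$ quadratic homoclinic tangencies depending smoothly on $K$. The homoclinic orbits avoid $\bar U$. The $i$-th one visits the support of $\chi_i$ exactly once, where $\chi_i=1$, and the others do not visit it.

Set $\sigma=\ell^{r+1}$, and fix $K_*\in I$ and $i$. Pair the fold orbits of (B) for $J_i$ with those for $J_i'$. Consider one pair, with words $(\alpha,\gamma)$ and $(\beta,\gamma')$. Truncate $\gamma$ and $\gamma'$ where $D_j$ first exceeds $\sigma^{-2}$, and follow the first by the reverse of the second. Use this as a middle word between $u=x_0$ and $v=x_k$, with past $\alpha$ and future $\beta$.

By (ii), $\varepsilon=\partial x_1/\partial v$ satisfies $|\varepsilon|\asymp\sigma^4$. The two remaining orbit equations are $E_A=E_B=0$, where
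$$
\begin{aligned}
E_A&=G(u)-F_\alpha(u)-x_1(u,v)-m_A,\\
E_B&=G(v)-F_\beta(v)-x_{k-1}(u,v)-m_B ,
\end{aligned}\tag{7}
$$
and $m_A,m_B$ are the integers of the two fold orbits. Let $(u_0,v_0)$ solve $\partial_uE_A=\partial_vE_B=0$ near $(x_c,x_c)$, and put $e=(E_A,E_B)(u_0,v_0)$. The truncation gives $e=O(\sigma^2)$.

Add a control $\zeta\chi_i(x)$ to $w$, and rescale:
$$u=u_0+\varepsilon\hat u,\quad v=v_0+\varepsilon\hat v,\quad K=K_*+\varepsilon^2\kappa,\quad \zeta=\varepsilon^2\hat\zeta,\quad e=\varepsilon^2(a_A,a_B).$$
Taylor's formula and (i) give, in $C^2$ on bounded sets as $\sigma\to0$,
$$
\begin{aligned}
\varepsilon^{-2}E_A&=a_A+q_A\hat u^2-\hat v+f_A\kappa+g_A\hat\zeta+o(1),\\
\varepsilon^{-2}E_B&=a_B+q_B\hat v^2-\hat u+f_B\kappa+o(1).
\end{aligned}\tag{8}
$$
Here $q_{A,B}\approx G''(x_c)/2$, $f_{A,B}\approx\partial_KG(x_c)$ and $g_A\approx1/G'(x_1)$ are all bounded away from zero.

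Solve the first equation for $\hat v$ and insert the result in the second. This gives a function $\Sigma(\hat u)$ that measures the distance of the unstable curve with past $\alpha$ from the stable curve with future $\beta$. Drop the $o(1)$ terms for the moment. For any $\hat u\ne0$ there is one choice of $(a_A,a_B)$ giving $\Sigma=\Sigma'=0$ at $\kappa=\hat\zeta=0$, and then
$$
\Sigma''=\frac1{\hat u}+8q_A^2q_B\hat u^2,\qquad
\Sigma_{\kappa}=f_B+\frac{f_A}{2q_A\hat u},\qquad
\Sigma_{\hat\zeta}=\frac{g_A}{2q_A\hat u}.\tag{9}
$$
The control that maintains the tangency has slope $-(f_A+2q_Af_B\hat u)/g_A$, which vanishes at a suitable $\hat u$. Given $\eta>0$, this slope is at most $\eta$ in modulus on an interval of length $\asymp\eta$. Since $\Sigma''$ has only one real zero, which is simple, we can choose $\hat u$ in that interval with $|\Sigma''|\ge c\eta$. Let $e^*=O(\sigma^8)$ be the corresponding value of $e$.

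The implicit function theorem now gives $\delta(\eta)>0$ with the following property. If $\sigma$ is small and
$$
|e-e^*|\le\sigma^9,\tag{10}
$$
then a quadratic tangency persists for $|K-K_*|\le L=\delta\sigma^8$, under a smooth control with $|\zeta'|\le2\eta$ and $|\zeta|\le3\eta L$. This conclusion survives relative changes $o(1)$ of $\varepsilon$ and of the coefficients in (8). The modifications made next produce only such changes.

To achieve (10) we use a random perturbation, an idea that Moreira and Yoccoz applied to intersections of Cantor sets [24]. Let $\chi$ be a bump supported in $(-1,1)$ and equal to 1 on $[-2/3,2/3]$. Add to $w$ the function
$$
\sigma\sum_j\omega_j\,\chi(x/\ell-j),\tag{11}
$$
summing over those $j$ with $j\ell$ near the $2N$ arcs. The $\omega_j$ are independent and uniform on $[-1,1]$. The $C^r$ norm of (11) is $O(\ell)$.

Our pair feels (11) only at $x_1$ and $x_{k-1}$, through at most six variables. By (B), different pairs involve disjoint sets of variables. Two of the six, $\omega$ and $\omega'$, multiply bumps that equal 1 near $x_1$ and $x_{k-1}$ respectively. The derivative of $(\omega,\omega')\mapsto e$ is $\sigma$ times a fixed invertible diagonal matrix, up to $o(\sigma)$. Its image therefore contains a square of half-side $c_1\sigma$ about the value at the origin. With probability bounded below, the other variables move $e$ by less than $c_1\sigma/8$; we condition on this.

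Now alter $\alpha$ and $\beta$. Copy each until $D_j$ first exceeds $C_1/\sigma$, continue with $n'$ arbitrary ordinary letters, and then repeat the letter of $O$ forever. The solutions of (7) become homoclinic to $O$. For large $C_1$, (6) shows that $e$ moves by less than $c_1\sigma/4$.

Different continuations have labels at least $c\sigma(2K_*)^{-n'}$ apart. Take the largest $n'$ for which this exceeds $10\sigma^9$. On each side there are then at least
$$
(K_*/2)^{n'}\ge c\,\sigma^{-8(1-\theta)},\qquad \theta=\frac{\ln4}{\ln2K_*},
$$
continuations.

For each pair of continuations, (10) has probability $\asymp\sigma^{16}$. These events are disjoint. Indeed, by (6), label changes $\Delta t_\alpha,\Delta t_\beta$ change the first component of $e$ by $-\Delta t_\alpha(1+O(K^{-2}))+O(\varepsilon\Delta t_\beta)$, and the second symmetrically. So each pair of fold orbits succeeds with probability at least $c\sigma^{16\theta}$.

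The pairs are independent, and there are at least $\ell^{-1/2}=\sigma^{-1/(2r+2)}$ of them. Take $K_0$ so large that
$$
32(r+1)\theta<1.\tag{12}
$$
Then, as $\ell\to0$, all $N$ values of $i$ succeed with probability tending to 1, uniformly in $K_*$.

Apply this to a grid of values $K_*$ with spacing $2L$. Some realization of (11) succeeds at 99% of them. At each of these, cut off the controls so that they are unchanged for $|K-K_*|\le L/2$ and vanish for $|K-K_*|\ge L$. Their norm in $\mathcal W$ is $O(\eta)$, and $\eta$ was arbitrary. Cutting off (11) near the ends of $I$ costs an arbitrarily small part of $I$. This proves (C).

From now on we work on one interval supplied by (C). Each further perturbation can be made arbitrarily small in $\mathcal W$, so it too can be cut off in $K$ at negligible cost. We first merge the $N$ tangencies into a segment along which the two manifolds coincide. The merging is due to Gonchenko, Turaev and Shilnikov [12], and has a parametric dissipative form in [17]. We give the version needed for area-preserving kicks.

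At the visit of a homoclinic orbit to its arc $J_i$, both manifolds are graphs over $x=x_1$. This holds because along the unstable curve $dx_1/du=\partial_uE_A+\partial_ux_1$, where the first term is $O(\varepsilon)$ and the second is close to $1/G'(x_1)$. Let $h^-$ be the vertical distance from the unstable curve before the kick, and $h^+$ that from the stable curve after it. Then
$$h^+=h^-+S_i(x).$$
A change of $w$ on this arc simply adds to the splitting function $S_i$.

We use Sternberg's normal form with parameters [25]. Near a saddle with positive multipliers of a smooth area-preserving family, there are area-preserving coordinates, smooth jointly with the parameter, in which the map is $(X,Y)\mapsto(\lambda(XY)X,\,Y/\lambda(XY))$ with $0<\lambda<1$.

A fixed iterate takes $(x,h^+)$ into this chart, and a fixed backward iterate does the same for a point $(x',h^-)$ near the same or another homoclinic orbit. By conservation of area they have the form
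$$
(X,Y)=\Big(\mathcal X(x)+O(h^+),\ \frac{h^+}{\mathcal X'(x)}+O(|h^+|^2)\Big),\qquad
(X,Y)=\Big(-\frac{h^-}{\mathcal Y'(x')}+O(|h^-|^2),\ \mathcal Y(x')+O(h^-)\Big),
$$
with $\mathcal X'\mathcal Y'\ne0$. Put $\nu=\lambda(0)^k$. During a passage of $k$ steps, $XY=O(\nu)$ and $X$ is multiplied by $\nu(1+O(k\nu))$. Such a passage is therefore described by
$$
h^+=\nu\mathcal A(x,x'),\quad h^-=\nu\mathcal B(x,x'),\qquad
\mathcal A\to\mathcal X'(x)\mathcal Y(x'),\quad \mathcal B\to-\mathcal X(x)\mathcal Y'(x').\tag{13}
$$
The errors are $O(k^C\nu)$, with any fixed number of derivatives in $x,x',K$.

Suppose $S_1$ vanishes to order exactly $n\ge2$ at $x=0$, and the second tangency is quadratic. Add a constant to $S_2$, and follow the first orbit by the second. The new stable curve is $h^+=\Gamma(x)=\nu\mathcal A(x,x'(x))$, where $x'(x)$ solves $S_2(x')+\nu\mathcal B(x,x')=\text{const}$.

Measure $x'$ from the critical point of $S_2+\nu\mathcal B(0,\cdot)$. Put
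$$s=\nu^{3/(2n-1)},\qquad x=sZ,\qquad x'=\sqrt{\nu s}\,V,$$
and choose the constant so that $V=t$ at $Z=0$. With $q=S_2''/2$, the equation becomes $q(V^2-t^2)+\mathcal B_xZ=o(1)$. Since $\nu\sqrt{\nu s}=s^n$, the Taylor coefficients of $\Gamma$ are
$$
\Gamma_j=O(\nu)+s^{n-j}\big(c_jt^{1-2j}+o(1)\big),\qquad
c_j=\mathcal A_{x'}\binom{1/2}{j}\Big(-\frac{\mathcal B_x}{q}\Big)^j\ne0 .\tag{14}
$$

The power $1-2n$ is odd, so we can choose $t(K)$ to make $\Gamma_n$ equal the $n$-th coefficient of $S_1$. Then add $\sum_{j<n}\Gamma_jx^j$ to $S_1$. The new splitting $S_1-\Gamma$ vanishes to order exactly $n+1$, because $|\Gamma_{n+1}|\asymp1/s$. Both perturbations, with their $K$-derivatives, are $O(k^Cs)$ and tend to zero as $k\to\infty$. The new orbit still visits the first arc only once.

After $r$ such steps the splitting $S$ vanishes to order $r+2$. Subtracting $S(x)\chi(x/\delta_0)$ costs $O(\delta_0)$ in $\mathcal W$, including the effect of the motion of the origin with $K$. We now have $S\equiv0$ on an interval around $x=0$, for all $K$ under consideration.

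We turn this segment into a trap. Add $\nu\psi(x)$ to the kick, with $\psi$ supported in the segment. If $\psi$ and its derivatives are bounded independently of $k$, this perturbation tends to zero. By (13), successive returns along passages of length $k$ obey
$$
\psi(x_j)=\mathcal X'(x_j)\mathcal Y(x_{j+1})+\mathcal X(x_{j-1})\mathcal Y'(x_j)+o(1),
$$
where $j$ now counts returns. Fix a small $d$, and put $\xi=x/d$ and $Q=\mathcal X'(0)\mathcal Y'(0)$. For $|\xi|\le1$ take
$$\psi=(\mathcal X\mathcal Y)'+Qd\,[\Psi(\xi)-2\xi].$$
Then
$$
\xi_{j+1}+\xi_{j-1}=\Psi(\xi_j)+O(d)+o(1),\tag{15}
$$
with any fixed number of derivatives. The return map preserves area in the coordinates $\xi$ and rescaled $h^+$.

The choice $\Psi=2\xi\cos1+\xi^3$ gives a non-resonant elliptic orbit with nonzero twist and period above $k$. This proves the second part of (A).

For the first part take an odd $m\ge5$ with $2/(m-2)<1/l$, and set
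$$
\Psi=2\xi\cos\frac{2\pi}m+\xi^{m-1}+\sum_{j=0}^{(m-3)/2}\vartheta_j\xi^{2j+1}.\tag{16}
$$
There is no resonance of order below $m$. Hence the rotation angle at the fixed point and its first $(m-3)/2$ Birkhoff coefficients are smooth functions of the map. For the limit of (15) at $\vartheta=0$, they equal $2\pi/m,0,\dots,0$.

Their Jacobian with respect to $\vartheta$ is triangular and invertible. Indeed, $\vartheta_0$ changes the angle, while for $j\ge1$ the monomial $\xi^{2j+1}$ changes the $j$-th coefficient and none before it. For small $d$ and large $k$ we can therefore restore these values exactly, by a small $\vartheta(K)$ whose derivative is bounded independently of $k$.

Since $m$ is odd, the only resonant monomial of degree $m-1$ is $\bar z^{m-1}$, and the term $\xi^{m-1}$ gives it a nonzero coefficient. In a suitable complex coordinate, the $m$-th iterate of the return map is
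$$
z\mapsto z+a\bar z^{\,m-1}+O(|z|^m),\qquad a>0,\tag{17}
$$
with bounds uniform in $K$, small $d$ and large $k$. Writing $\phi=\arg z$, one such iterate gives
$$
\Delta|z|=a|z|^{m-1}\big(\cos m\phi+O(|z|)\big),\qquad
\Delta\phi=-a|z|^{m-2}\big(\sin m\phi+O(|z|)\big).
$$
So there is a uniform $r_1$ such that an orbit in the sector $|\phi|\le\pi/3m$ stays there, moving outwards with speed $\asymp|z|^{m-1}$, until $|z|$ reaches $r_1$. The part of the sector with $0<|z|\le\rho$ has area $\asymp\rho^2$. Its points need at least $c\rho^{2-m}$ returns to reach radius $2\rho$, and they avoid $\bar U$ meanwhile.

It remains to send these points to $U$. A single return rotates $z$ by about $2\pi/m$, so $\xi$ is at least a constant times $|z|$ once in every $m$ returns. Hence there are uniform constants $R_1>0$ and $n_1$ with two properties. Every orbit of the sector has $\xi>R_1$ before it reaches radius $r_1$. Before that moment it has at most $n_1$ returns with $R_1/2<\xi\le R_1$.

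Divide $(R_1/2,R_1]$ into $4n_1$ equal intervals. Let $W_i(\xi)$ be a smooth step that rises from 0 to 1 across the $i$-th interval and stays 1 up to $\xi=1$. Add $HW_i$ to $\psi$; this does not affect (17) near the origin.

An orbit that jumps over the $i$-th interval leaves with $h^+/\nu=\mathcal X'(0)\mathcal Y(0)+H+O(d)+o(1)$. After the next passage it is at
$$
X=O(\nu),\qquad Y=\mathcal Y(0)+H/\mathcal X'(0)+O(d)+o(1).
$$
The unstable manifold of $O$ meets $U$, so some point $(0,Y_*)$ has an iterate in $U$. After subdividing the parameter interval, we may use one $Y_*$ on each piece. Choose $H(K)$ so that the leading value of $Y$ is $Y_*$. For small $d$ and large $k$, every orbit that jumps over the $i$-th interval then enters $U$.

Fix such $d$ and $k$, with $k$ large enough that all $4n_1$ possible perturbations are small, and only then fix a small $\rho$. Each orbit fails to jump for at most a quarter of the indices $i$. Average over the orbits and over $K$. There is one $i$ such that, for at least half of the parameters, at least half of the area with $|z|\le\rho$ in the sector enters $U$. For these parameters, with $\tau=\lfloor c\rho^{2-m}\rfloor$,
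$$
\bar\mu(\tau)\ge c'\rho^2\ge c''\,\tau^{-2/(m-2)} .\tag{18}
$$
The constant $c''$ does not depend on $\rho$, so (18) implies (4) when $\rho$ is small. The parameters retained have measure at least $|I|/5$. This proves (A) and the theorem.

The theorem has clear limits. It concerns large $K$ and a generic $w$, which may be arbitrarily small. It does not decide the case $w=0$ or the critical golden curve. It also does not cover families with two or more derivatives in $K$, since the cut-off controls in (C) have small first derivatives but large second derivatives. We have averaged over the area of $U$ without assuming ergodicity; the slow orbits reach $U$ along the unstable manifold of $O$.

Finally, (2) is a lower limit, and the times in (18) are extremely long. The result is therefore compatible with the slope near 1.5 seen in simulations, but it shows that for these families such a slope cannot be the asymptotic law.

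In conclusion, for generic $C^1$ families of kicks near the standard one, and almost every large $K$, the phase space is divided and no bound $P(\tau)=O(\tau^{-p})$ with $p>1$ holds. If a recurrence exponent exists, it equals 1, and in any case every moment of the recurrence time of order above 1 is infinite. By (3) the sum $\sum_\tau\mu(\tau)$, which represents the correlation integral in [4], diverges.
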